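\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\LL}{\mathcal L}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\eps}{\varepsilon}

\title[Long resonators for cusp forms]{The maximal growth of twisted $L$-values and long resonators for cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove omega results of Bondarenko--Seip strength for $L$-functions of cusp forms in the conductor aspect. They hold at the central point for the Dirichlet twists of any cusp form on $\GL_2$ or $\GL_3$ and for newforms of weight $2$ on $\Gamma_0(N)$, and at bounded height on the critical line in every degree. The proofs are unconditional and use no positivity of the coefficients.
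\end{abstract}

\maketitle

\section{Introduction}

This article shows that the large values found by Bondarenko and Seip for the Riemann zeta function also occur among $L$-functions of cusp forms. Write $\log_j$ for the $j$-fold iterated logarithm and put
\[ \LL(x)=\LL_{1/2}(x)=\sqrt{\frac{\log x\,\log_3x}{\log_2x}},\qquad \LL_\sigma(x)=\frac{(\log x)^{1-\sigma}}{(\log_2x)^\sigma}\quad(\tfrac12<\sigma<1). \]
All $L$-functions are normalized to have their central point at $\frac12$. In degree two, our results have the following consequence.

\begin{theorem}\label{simple}
Let $f$ be a holomorphic or Maass cuspidal newform. As $x\to\infty$,
\[ \max_{\operatorname{cond}(\chi)\le x}|L(\tfrac12,f\otimes\chi)|\ge\exp\Big(\big(\tfrac1{\sqrt2}+o(1)\big)\LL(x)\Big), \]
where $\chi$ runs through the primitive Dirichlet characters. If $g$ runs through the newforms of weight $2$ and trivial character on $\Gamma_0(N)$ with $N\le x$, then
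\[ \max_g|L(\tfrac12,g)|\ge\exp\big((1+o(1))\LL(x)\big). \]
\end{theorem}

Sharper statements, and their analogues in higher degree, are given in \S\ref{results}. Two comments are in order. First, to our knowledge all earlier lower bounds for these families have a constant times $\sqrt{\log x/\log_2x}$ in the exponent, so the improvement is one of order of magnitude. Second, it matters that the conductor varies. Our proofs discard a sparse set of moduli. They say nothing about a prescribed modulus, about the $t$-aspect of a fixed $L$-function, or about forms of fixed level.

\subsection{The growth of central values}

We are concerned with the following question.
\begin{center}\itshape
How large can $|L(\frac12)|$ be when $L$ runs through the members of conductor at most $x$ of a family of $L$-functions?
\end{center}
Farmer, Gonek and Hughes \cite{FGH} conjecture that the logarithm of the maximum has order $\sqrt{\log x\log_2x}$. The resonance method of Soundararajan \cite{So1} gives lower bounds of the shape
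\begin{equation}\label{short}
\exp\Big(c\sqrt{\log x/\log_2x}\Big).
\end{equation}
It compares the averages of $L(\frac12)|R|^2$ and of $|R|^2$ over the family, where the resonator $R$ is a Dirichlet polynomial of length a small power of $x$. In degree two, \eqref{short} has been obtained for modular forms of growing weight \cite{So1,GL}, for the twists of a fixed form by characters of prime modulus \cite[Chapter 7]{BFKMMS}, and for quadratic twists (see \cite{Hua} for recent work). For a large class of $L$-functions it is known in the $t$-aspect \cite{AP}.

\subsection{Long resonators}

Building on an idea of Aistleitner \cite{Ai}, Bondarenko and Seip \cite{BS1,BS2} proved that $\max_{t\le x}|\zeta(\frac12+it)|\ge\exp(c\LL(x))$. De la Bret\`eche and Tenenbaum \cite{BT} showed that any $c<\sqrt2$ is allowed, and obtained a bound of the same shape for even Dirichlet characters of prime modulus. Quadratic Dirichlet characters were treated under GRH in \cite{DM}.

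The resonators in these works have few terms, but they are supported on integers larger than any power of $x$. For $\zeta$ and for even characters the off-diagonal terms are not estimated: they are nonnegative, and are dropped. This requires nonnegative Dirichlet coefficients. Soundararajan \cite[\S7]{So2} singles out the need for positivity as the main limitation of the method, and points out that it fails already for odd characters.

The same obstacle appears for $\frac12<\sigma<1$. Montgomery \cite{Mo} showed that $\log|\zeta(\sigma+it)|$ reaches the order $\LL_\sigma(t)$, which he expected to be maximal. Aistleitner and Pa\'nkowski \cite{AP} conjecture this lower bound for general $L$-functions, and prove it with $\log_2t$ in place of $(\log_2t)^\sigma$.

\subsection{Twists beyond $\GL_1$}\label{results}

Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_d$ over $\Q$, with $L(s,\pi)=\sum\lambda_\pi(k)k^{-s}$. The first two theorems imply Theorem~\ref{simple}.

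\begin{theorem}\label{gltwo}
Let $d=2$ and $\eps>0$.
\begin{enumerate}
\item Let $0<c<1/\sqrt2$. For all but $O(x^{3/4+c^2/2+\eps})$ primes $q\le x$ there is a nontrivial character $\chi$ modulo $q$ with
\[ |L(\tfrac12,\pi\otimes\chi)|\ge\exp(c\LL(q)). \]
If $c\le2/5$, the number of exceptions is $O(x^{5c^2/4+\eps})$.
\item Let $\frac12<\sigma<1$. There is $c>0$ such that for all but $O(x^\eps)$ primes $q\le x$, some nontrivial $\chi$ modulo $q$ satisfies $|L(\sigma,\pi\otimes\chi)|\ge\exp(c\LL_\sigma(q))$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{newforms}
Let $0<c<1$ and $\eps>0$. For all but $O(x^{(1+c^2)/2+\eps})$ primes $q\le x$ with $q\equiv1\pmod4$, there is a newform $g$ of weight $2$, level $32q^2$ and trivial character with
\[ |L(\tfrac12,g)|\ge\exp\big(c\LL(32q^2)\big). \]
\end{theorem}

The forms $g$ that we produce have complex multiplication by $\Q(i)$.

We call $\pi$ \emph{moderate} if $\sum_{p\le x}|\lambda_\pi(p)|^4\ll x/\log x$. This holds when $d\le2$, and whenever $\pi$ satisfies the Ramanujan conjecture. The omega results on the critical line do not require it.

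\begin{theorem}\label{glthree}
Let $d=3$ and $0<c<1/2$. There are infinitely many primitive characters $\chi$ with $|L(\frac12,\pi\otimes\chi)|\ge\exp(c\LL(\operatorname{cond}\chi))$. If $\pi$ is moderate, there is one with conductor in $[x/4,x]$ for every large $x$.
\end{theorem}

\begin{theorem}\label{gld}
Let $d\ge1$, $0<c<\sqrt2$ and $\eps>0$. There is $T>0$ such that
\begin{equation}\label{gldbound}
\max_{\substack{\chi\bmod q\\ \chi\ne1}}\ \max_{|t|\le T}|L(\sigma+it,\pi\otimes\chi)|\ge\exp(c\LL_\sigma(q))
\end{equation}
holds with $\sigma=\frac12$ for infinitely many primes $q$. If $\pi$ is moderate, it holds for all but $O(x^{c^2/2+\eps})$ primes $q\le x$. If $\pi$ is moderate and $\frac12<\sigma<1$, then \eqref{gldbound} holds with suitable $c,T>0$ for all but $O(x^\eps)$ primes $q\le x$.
\end{theorem}

Thus the constant $\sqrt2$ known for $\zeta$ is reached in every degree. The statements for $\sigma>\frac12$ are conductor aspect analogues of the conjecture in \cite{AP}; they do not imply the conjecture itself, which concerns the $t$-aspect.

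\subsection{A first moment asymptotic}

The main ingredient is Proposition~\ref{moment}, an asymptotic formula for a first moment against a long resonator. An off-diagonal term survives modulo $q$ only if $q$ divides a certain nonzero integer. That integer is huge, but it has few prime factors, so the term is small on average over $q$.

This count of prime divisors is not new. It is classical in the study of multiplicative orders, and the recent preprint \cite{Odd} combines it with long resonators to treat odd Dirichlet characters for almost all prime moduli. It is used for small values of Dirichlet $L$-functions in \cite{Small}. These are the works closest to ours, and both concern degree one.

What we add is a long resonator for complex multiplicative coefficients that need not satisfy the Ramanujan bound (Proposition~\ref{resonator}), a self-dual family in degree two to which the count applies, and the estimates needed in degree two and higher. The weights in the resonator are modeled on \cite{BS1}, and the use of both positive and negative exponents comes from \cite{BT}. In degree three we use factorable moduli, following Luo \cite{Luo}.

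\section{Preliminaries}

Throughout, $\sigma\in[\frac12,1)$ is fixed and $Q$ and $N$ are large. Implied constants may depend on $\pi$, on $\lambda$ and on fixed parameters such as $\sigma$, $c$, $\theta$ and $\eps$.

\subsection{Admissible coefficients}

For coprime positive integers $a,b$ put $h(a/b)=ab$. Let $\lambda:\Q_{>0}\to\mathbb C$ be multiplicative, meaning that $\lambda(1)=1$ and $\lambda(\prod p^{e_p})=\prod\lambda(p^{e_p})$. Define
\[ w(p)=|\lambda(p)|+|\lambda(p^{-1})|,\qquad v(p)=|\lambda(p^2)|+|\lambda(p^{-2})|. \]

\begin{definition}
We call $\lambda$ \emph{admissible} with constant $\kappa>0$ if $\lambda(p)\lambda(p^{-1})\ge0$ for all $p$ and, for some $0<\delta\le\frac12$,
\begin{gather}
\sum_{h(r)\le x}|\lambda(r)|^2\ll x,\label{A1}\\
w(p)\ll p^{1/2-\delta},\label{A2}\\
\sum_{p\le x}w(p)^2\sim\kappa\,x/\log x.\label{A3}
\end{gather}
We call it \emph{moderate} if in addition $\sum_{p\le x}w(p)^4\ll x/\log x$.
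\end{definition}

There are $O(X\log X)$ rationals $r$ with $h(r)\le X$, so \eqref{A1} gives
\begin{equation}\label{lone}
\sum_{h(r)\le X}|\lambda(r)|h(r)^{-1/2}\ll X^{1/2}\log X.
\end{equation}

\subsection{Automorphic $L$-functions}

Extend $\lambda_\pi$ by zero from the positive integers to $\Q_{>0}$.

\begin{lemma}
The function $\lambda_\pi$ is admissible with $\kappa=1$. It is moderate if $d\le2$.
\end{lemma}

\begin{proof}
Rankin--Selberg theory gives \eqref{A1}, and \eqref{A2} holds with $\delta=1/(d^2+1)$ by \cite{LRS}. Write $-L'/L(s,\pi)=\sum\Lambda(k)a_\pi(k)k^{-s}$, so that $a_\pi(p)=\lambda_\pi(p)$. Then $\sum_{k\le x}\Lambda(k)|a_\pi(k)|^2\sim x$ by \cite{LWY}. Hypothesis H states that $\sum_p|a_\pi(p^j)|^2(\log p)^2p^{-j}$ converges for each $j\ge2$. It is classical for $d\le4$ and was proved for all $d$ by Jiang \cite{Ji}. Together with the bound of \cite{LRS} for large $j$, it shows that the higher prime powers contribute $o(x)$. This gives \eqref{A3}.

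The last claim is trivial for $d=1$. For $d=2$ and unramified $p$ we have $|\lambda_\pi(p)|^2=1+\lambda_{\operatorname{Ad}\pi}(p)$. By \cite{GJ}, $\operatorname{Ad}\pi$ is an isobaric sum of unitary cuspidal representations, and we apply \eqref{A3} to each of them.
\end{proof}

For $d=2$ we also use the bound $\lambda_\pi(k)\ll k^{7/64+\eps}$ of Kim and Sarnak \cite{KS}.

Let $q_\pi$ be the conductor of $\pi$. Let $\chi$ be an even primitive character of modulus $q>1$ coprime to $q_\pi$, with Gauss sum $\tau(\chi)$. Then $L(s,\pi\otimes\chi)=\sum\lambda_\pi(k)\chi(k)k^{-s}$ is entire, and (see \cite{LRS})
\begin{gather*}
L(s,\pi\otimes\chi)=W(\pi\otimes\chi)\,(q_\pi q^d)^{1/2-s}\gamma(s)L(1-s,\widetilde\pi\otimes\overline\chi),\\
W(\pi\otimes\chi)=W_q\,\chi(q_\pi)\big(\tau(\chi)/\sqrt q\big)^d.
\end{gather*}
Here $W_q$ has modulus $1$ and depends only on $\pi$ and $q$. The factor $\gamma(s)$ depends only on $\pi$, is holomorphic for $\operatorname{Re}s\le\frac12$, and grows polynomially in vertical strips there. The convexity bound implies
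\begin{equation}\label{convex}
L(s,\pi\otimes\chi)\ll\big(q(1+|\operatorname{Im}s|)\big)^d\qquad(\operatorname{Re}s\ge\tfrac12).
\end{equation}

Put $\Phi(y)=\frac1{2\pi i}\int_{(2)}y^{-u}e^{u^2}\frac{du}u=\frac12\operatorname{erfc}(\frac12\log y)$. Then $0\le\Phi\le1$, $\Phi(y)=1+O(y)$, and $\Phi(y)\ll_Ay^{-A}$ for all $A>0$.

\begin{lemma}\label{afe}
Let $1\le X\le Q^d$, let $\eps>0$ be small and put $Y=Q^{d+\eps}/X$. There is a complex measure $\mu$ of total variation $O(1)$ on the line $\operatorname{Re}s=\frac12-\eps$ such that, for all $\chi$ as above with $q\le8Q$,
\[ L(\sigma,\pi\otimes\chi)=\sum_{k\le XQ^\eps}\frac{\lambda_\pi(k)\chi(k)}{k^\sigma}\Phi\Big(\frac kX\Big)+\int B(s,\chi)\,d\mu(s)+O(Q^{-1}), \]
where
\[ B(s,\chi)=W(\pi\otimes\chi)\,q^{d(1/2-s)}\sum_{k\le Y}\overline{\lambda_\pi(k)\chi(k)}\,k^{s-1}. \]
\end{lemma}

\begin{proof}
Consider
\[ \frac1{2\pi i}\int_{(3)}L(s,\pi\otimes\chi)X^{s-\sigma}e^{(s-\sigma)^2}\frac{ds}{s-\sigma}. \]
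It equals the first sum in the statement up to $O(Q^{-1})$. Move the contour to $\operatorname{Re}s=-1$, which picks up $L(\sigma,\pi\otimes\chi)$, then apply the functional equation and expand the Dirichlet series. For the terms $k>Y$ move to $\operatorname{Re}s=-A$, where they contribute $O_A(Q^{d/2-\eps A})$. For the other terms move to $\operatorname{Re}s=\frac12-\eps$, where $|X^{s-\sigma}|\le1$.
\end{proof}

\subsection{Averages of Gauss sums}

For a prime $p\ge5$, let $\E_p$ be the average over the $(p-3)/2$ even nontrivial characters modulo $p$. Opening the Gauss sums and applying Weil's bound for Kloosterman sums gives, uniformly in $a$,
\begin{equation}\label{weil}
\E_p\,(\tau(\chi)/\sqrt p)^2\chi(a)\ll p^{-1/2}.
\end{equation}
Define $K_p(a)=\sqrt p\;\E_p\,(\tau(\chi)/\sqrt p)^3\overline\chi(a)$. Then $K_p(0)=0$, and for $a\not\equiv0$
\[ K_p(a)=\mathrm{Kl}_3(a)+\mathrm{Kl}_3(-a)+O(1/p),\qquad \mathrm{Kl}_3(a)=\frac1p\sum_{xyz\equiv a}e\Big(\frac{x+y+z}p\Big). \]
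Deligne's bound gives $K_p(a)\ll1$. For all $j$, and all nonzero $a,b$ with $a\not\equiv\pm b$, we have
\begin{equation}\label{corr}
\sum_{x\bmod p}K_p(x)e\Big(\frac{jx}p\Big)\ll\sqrt p,\qquad \sum_{x\bmod p}K_p(ax)\overline{K_p(bx)}e\Big(\frac{jx}p\Big)\ll\sqrt p.
\end{equation}
The first bound is a restatement of \eqref{weil}. The second follows from the estimate $\sum_x\mathrm{Kl}_3(ax)\overline{\mathrm{Kl}_3(bx)}e(jx/p)\ll\sqrt p$ for $a\not\equiv b$, which goes back to \cite{FI} and its appendix by Birch and Bombieri; see also \cite[\S3]{FKM}.

\subsection{Hecke characters of $\Q(i)$}\label{hecke}

Let $\psi$ be the Hecke character of conductor $(1+i)^3$ given by $\psi((\alpha))=\alpha/|\alpha|$ for $\alpha\equiv1\bmod(1+i)^3$. It is attached to the curve $y^2=x^3-x$ and has root number $W(\psi)=1$. For odd positive integers $b$ we have $\psi((b))=\chi_{-4}(b)$.

Let $q\equiv1\pmod 4$ be prime and fix a prime ideal $\mathfrak q$ above $q$. Let $\Xi_q$ be the group of Hecke characters
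\[ \xi((\alpha))=\omega(\alpha/\overline\alpha\bmod\mathfrak q), \]
where $\omega$ runs through the characters of $(\mathbb Z[i]/\mathfrak q)^\times$ with $\omega(i)=1$. It has order $(q-1)/4$. Each $\xi\ne1$ has conductor $(q)$, and is trivial on $(1+i)$ and on the rational integers prime to $q$.

\begin{lemma}\label{cm}
For $\xi\in\Xi_q-\{1\}$, the function $L(s,\psi\xi)$ is the $L$-function of a newform of weight $2$, level $32q^2$ and trivial character, and
\begin{equation}\label{cmafe}
L(\tfrac12,\psi\xi)=2\sum_{(\mathfrak a,2q)=1}\frac{\psi\xi(\mathfrak a)}{\sqrt{\mathrm N\mathfrak a}}\exp\Big(-\frac{2\pi\,\mathrm N\mathfrak a}{\sqrt{32}\,q}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The character $\psi\xi$ is primitive, with conductor of norm $8q^2$. By \cite[Theorem 4.8.2]{Mi} its theta series is a newform of weight $2$, level $4\cdot8q^2$ and character $b\mapsto\chi_{-4}(b)\psi\xi((b))=1$. The conductors of $\psi$ and $\xi$ are coprime and $\xi$ has finite order, so the rule for unramified twists of local constants \cite[\S3.4]{Ta} gives
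\[ W(\psi\xi)=W(\psi)W(\xi)\,\psi((q))\,\xi((1+i))^3=W(\xi). \]
The representation induced from $\xi$ is orthogonal, so $W(\xi)=1$ by \cite{FQ}. Now \eqref{cmafe} is the standard series for the central value of a newform of weight $2$ with root number $1$.
\end{proof}

Let $\Gamma_1\subset\Q_{>0}$ be the group generated by the primes $p\equiv1\pmod4$, and choose a prime ideal $\mathfrak p$ above each of them. For $r=\prod p^{e_p}\in\Gamma_1$ put
\[ \mathfrak a_r=\prod_{e_p>0}\mathfrak p^{e_p}\prod_{e_p<0}\overline{\mathfrak p}^{\,-e_p}. \]
Every ideal of odd norm is uniquely of the form $b\mathfrak a_r$ with $b$ an odd positive integer, and its norm is $b^2h(r)$. The map $r\mapsto\psi(\mathfrak a_r)$ is a character of $\Gamma_1$, which we extend by zero to a function $\lambda_\psi$ on $\Q_{>0}$. For this function $w(p)=2$ if $p\equiv1\pmod4$ and $w(p)=0$ otherwise. Hence $\lambda_\psi$ is admissible and moderate, with $\kappa=2$.

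\section{First moments against long resonators}

In this section we reduce the theorems to two inputs. One is the existence of resonators, which is proved in \S\ref{construction}. The other is an approximation of $L$-values by Dirichlet polynomials, which is supplied in \S\ref{extreme}.

\subsection{Families of small bias}

Let $\Gamma\subset\Q_{>0}$ be generated by a set of primes. A \emph{family} on $\Gamma$ at scale $Q$ is a random pair $(q,\chi)$ taking finitely many values. Here $q$ is an integer all of whose prime factors exceed $Q^{1/2}$, and $\chi$ is a unitary character of $\{r\in\Gamma:(h(r),q)=1\}$, extended by zero to $\Gamma$. The \emph{bias} of the family is
\[ \eta=\sup_r\ \E\,\big|\E(\chi(r)\mid q)\big|, \]
where $r\in\Gamma$ satisfies $r\ne1$ and $\log h(r)\le\exp(\sqrt{\log Q})$. We need three families. Let $\mathcal B$ be a nonempty set of primes in $(Q,2Q]$.
\begin{itemize}
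\item[(F1)] $\Gamma=\Q_{>0}$, $q$ is uniform in $\mathcal B$, and $\chi$ is uniform among the even nontrivial characters modulo $q$.
\item[(F2)] $\Gamma=\Gamma_1$, the primes in $\mathcal B$ are $1$ modulo $4$, $q$ is uniform in $\mathcal B$, and $\chi(r)=\xi(\mathfrak a_r)$ with $\xi$ uniform in $\Xi_q-\{1\}$.
\item[(F3)] $\Gamma=\Q_{>0}$, $q=q_1q_2$ and $\chi=\chi_1\chi_2$. The pairs $(q_j,\chi_j)$ are independent, $q_j$ is uniform among the primes in $(j\sqrt Q,2j\sqrt Q]$, and $\chi_j$ is uniform among the even nontrivial characters modulo $q_j$.
\end{itemize}

\begin{lemma}\label{bias}
The families (F1) and (F2) have bias $O(Q^\eps/|\mathcal B|)$, and (F3) has bias $O(Q^{-1+\eps})$.
\end{lemma}

\begin{proof}
Let $r\ne1$. In (F1) write $r=a/b$ in lowest terms and put $\Delta=a^2-b^2$. In (F2) write $\mathfrak a_r=(\alpha)$ and put $\Delta=\operatorname{Im}(\alpha^4)$, which is nonzero because $\mathfrak a_r\ne\overline{\mathfrak a_r}$. In both cases $0<|\Delta|\le h(r)^2$.

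If every even character modulo $q$ takes the value $1$ at $r$, then $q\mid a^2-b^2$. If every $\xi\in\Xi_q$ takes the value $1$ at $\mathfrak a_r$, then $\mathfrak q\mid\alpha^4-\overline\alpha^4$, so again $q\mid\Delta$. By orthogonality,
\begin{equation}\label{orth}
|\E(\chi(r)\mid q)|\le1_{q\mid\Delta}+O(1/q).
\end{equation}
The integer $\Delta$ has at most $3\log h(r)\ll Q^\eps$ prime factors, which proves the first claim. In (F3) the quantity to be bounded is a product of two averages, and the same argument shows that each is $O(Q^{-1/2+\eps/2})$.
\end{proof}

\subsection{Resonators}

Let $\lambda$ be admissible and put $H=\exp((\log N)^{2/3})$. A \emph{cutoff} is a function $V:\Q_{>0}\to\mathbb C$ with $|V|\le3$ such that $|V(r)-1|\le1/H$ whenever $h(r)\le H$.

\begin{definition}
A \emph{resonator} of size $N$ and gain $G\in\mathbb C$ is a function $\rho$ on a set $M\subset\Q_{>0}$ with the following properties.
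\begin{itemize}
\item[(R1)] $|M|\le N$ and $\sum_{m\in M}|\rho(m)|^2\le1$.
\item[(R2)] For $m\in M$ the integer $h(m)$ is squarefree, and its prime factors satisfy $p\le(\log N)^{1/\delta}$ and $w(p)\ne0$.
\item[(R3)] For every cutoff $V$,
\[ \Big|\sum_{m,n\in M}\rho(m)\overline{\rho(n)}\,\frac{\lambda(n/m)}{h(n/m)^\sigma}\,V(n/m)-G\Big|\le1. \]
\end{itemize}
\end{definition}

\begin{proposition}\label{resonator}
Let $\sigma=\frac12$ and $0<c_0<\sqrt{2\kappa}$. For an unbounded set of $N$ there is a resonator of size $N$ with
\begin{equation}\label{gain}
|G|\ge\exp(c_0\LL_\sigma(N)).
\end{equation}
If $\lambda$ is moderate, there is one for every large $N$. If $\lambda$ is moderate and $\frac12<\sigma<1$, there is $c_0>0$ such that \eqref{gain} can be achieved for every large $N$.
\end{proposition}

\subsection{Diagonal and off-diagonal terms}

\begin{proposition}\label{moment}
Consider a family on $\Gamma$ at scale $Q$ with bias $\eta$. Let $\lambda$ be admissible and supported on $\Gamma$, and let $\rho$ be a resonator of size $N\le Q$ and gain $G$. Let $2\le X\le Q^2$, and for each $q$ let $V_q$ be a cutoff that vanishes for $h(r)>X$. Put
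\[ R=\sum_{m\in M}\rho(m)\chi(m),\qquad D=\sum_{r\in\Gamma}\frac{\lambda(r)\chi(r)}{h(r)^\sigma}V_q(r). \]
If
\begin{equation}\label{range}
\eta NX^{1/2}\log Q\le1,
\end{equation}
then $\E|R|^2\le2$ and $\E(D|R|^2)=G+O(1)$. Consequently, a random variable $F$ with
\begin{equation}\label{approx}
\E\big((F-D)\chi(m/n)\big)\ll1/N\qquad(m,n\in M)
\end{equation}
satisfies $\max|F|\ge\frac12|G|-O(1)$.
\end{proposition}

\begin{proof}
By (R2), $M$ lies in $\Gamma$ and each $h(m)$ is coprime to $q$. Therefore
\[ \E(D|R|^2)=\sum_{m,n\in M}\rho(m)\overline{\rho(n)}\sum_r\frac{\lambda(r)}{h(r)^\sigma}\,\E\Big(V_q(r)\,\E(\chi(rm/n)\mid q)\Big). \]
The terms with $r=n/m$ contribute $G+O(1)$ by (R3). For the other terms, (R2) and Chebyshev's estimate give $\log h(rm/n)\ll(\log Q)^{1/\delta}$, so the expectation is at most $3\eta$ in absolute value. Since $(\sum|\rho(m)|)^2\le N$ by (R1), these terms contribute $O(\eta NX^{1/2}\log Q)$ by \eqref{lone}. In the same way $\E|R|^2\le1+\eta N\le2$. Finally \eqref{approx} gives $\E((F-D)|R|^2)\ll1$, and $|\E(F|R|^2)|\le2\max|F|$.
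\end{proof}

\section{Extreme values of twisted $L$-functions}\label{extreme}

We now prove the theorems of \S\ref{results}. In each case $N=Q^\theta$ with $0<\theta<1$ fixed, and $\rho$ is given by Proposition~\ref{resonator}. Thus $Q$ runs through an unbounded set, which contains all large numbers when the coefficients are moderate. For $q\asymp Q$,
\begin{equation}\label{gainq}
\log|G|\ge(c_0\theta^{1-\sigma}+o(1))\LL_\sigma(q).
\end{equation}
Within the estimates, $\eps$ is taken small in terms of the other parameters.

\subsection{Degree two}

\begin{proof}[Proof of Theorem~\ref{gltwo}]
Assume that
\[ \text{(a) }\ \theta<\tfrac14,\ \beta>\theta+\tfrac34\qquad\text{or}\qquad\text{(b) }\ \theta<\tfrac{11}{128},\ \beta>\tfrac52\theta. \]
We claim that for every set $\mathcal B$ of at least $Q^\beta$ primes in $(Q,2Q]$, the variable $F=L(\sigma,\pi\otimes\chi)$ on the family (F1) satisfies $\max|F|\ge\frac12|G|-O(1)$.

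The bias is $O(Q^{-\beta+\eps})$ by Lemma~\ref{bias}. Apply Lemma~\ref{afe} with $X=Q^{3/2}$, so that $Y=Q^{1/2+\eps}$. For $r=m/n$ with $m,n\in M$, the bounds \eqref{weil} and \eqref{lone} give
\begin{equation}\label{dualtwo}
\E(B(s,\chi)\chi(r))\ll Q^{2\eps}Q^{-1/2}Y^{1/2}\log Q\ll Q^{-1/4+3\eps}\ll1/N.
\end{equation}

In case (a) let $D$ be the first sum in Lemma~\ref{afe}. Its weight is a cutoff and its length is $Q^{3/2+\eps}$. Hence \eqref{range} holds, and \eqref{approx} follows from \eqref{dualtwo}.

In case (b) let $D$ be the part $k\le N^3$ of that sum. Again \eqref{range} holds. For $N^3<k\le Q^{3/2+\eps}$ we use the Kim--Sarnak bound together with
\[ |\E(\chi(kr)\mid q)|\le1_{kr\equiv\pm1\ (q)}+O(1/q). \]
For each $q$, these $k$ contribute to the left-hand side of \eqref{approx} at most a constant times
\[ (N^3)^{-25/64+\eps}+Q^{-1}(Q^{3/2+\eps})^{39/64+\eps}\ll N^{-1}+Q^{-11/128+3\eps}\ll1/N. \]
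In both cases the claim follows from Proposition~\ref{moment}.

Now let $c<c_0\theta^{1-\sigma}$. Let $\mathcal B$ be the set of primes in $(Q,2Q]$ such that $|L(\sigma,\pi\otimes\chi)|<\exp(c\LL_\sigma(q))$ for all $\chi\ne1$. The claim and \eqref{gainq} force $|\mathcal B|<Q^\beta$ for large $Q$, so there are $O(x^\beta)$ exceptions up to $x$. For part (1), take $\theta$ slightly larger than $c^2/2$ and $c_0$ close to $\sqrt2$. Case (b) is available for $c\le\frac25$ because $\frac2{25}<\frac{11}{128}$. For part (2), use case (b) with $\theta$ small.
\end{proof}

\subsection{Newforms with trivial character}

\begin{proof}[Proof of Theorem~\ref{newforms}]
Put $\Psi(y)=\sum_{b\ge1}\chi_{-4}(b)b^{-1}e^{-b^2y}$. The series is alternating, so $0\le\Psi(y)\le e^{-y}$. The function $b\mapsto(1-e^{-b^2y})/b$ is unimodal and bounded by $\sqrt y$, so partial summation gives $\Psi(y)=\frac\pi4+O(\sqrt y)$. Writing $\mathfrak a=b\mathfrak a_r$ in \eqref{cmafe}, we obtain on the family (F2)
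\[ \frac2\pi L(\tfrac12,\psi\xi)=\sum_{r\in\Gamma_1}\frac{\lambda_\psi(r)\chi(r)}{h(r)^{1/2}}\cdot\frac4\pi\Big(\Psi(y_r)-\frac{\Psi(q^2y_r)}q\Big),\qquad y_r=\frac{2\pi h(r)}{\sqrt{32}\,q}. \]
Call the left-hand side $F$, and let $D$ be the part $h(r)\le Q^{1+\eps}$ of the sum. The weight in $D$ is a cutoff, and $F-D\ll Q^{-1}$. By Lemma~\ref{bias}, condition \eqref{range} holds if $|\mathcal B|\ge Q^\beta$ with $\beta>\theta+\frac12$. So Proposition~\ref{moment} applies to every such $\mathcal B$.

Here $\kappa=2$, so any $c_0<2$ is allowed, and $2\sqrt\theta\,\LL(q)\sim\sqrt{2\theta}\,\LL(32q^2)$. Take $\theta$ slightly larger than $c^2/2$, and let $\mathcal B$ be the set of exceptional primes in $(Q,2Q]$. As before we find $|\mathcal B|<Q^\beta$, and Lemma~\ref{cm} provides the newform.
\end{proof}

\subsection{Degree three}

\begin{proof}[Proof of Theorem~\ref{glthree}]
Let $\theta<\frac18$ and $F=L(\frac12,\pi\otimes\chi)$ on the family (F3). Apply Lemma~\ref{afe} with $X=Q^{7/4}$ and $Y=Q^{5/4+\eps}$, and let $D$ be the first sum there. Lemma~\ref{bias} gives \eqref{range}. For \eqref{approx} it suffices to show that
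\begin{equation}\label{dualthree}
\E(B(s,\chi)\chi(r))\ll Q^{-1/8+4\eps}
\end{equation}
for $\operatorname{Re}s=\frac12-\eps$ and $r=m/n$ with $m,n\in M$.

Since $\tau(\chi_1\chi_2)=\chi_1(q_2)\chi_2(q_1)\tau(\chi_1)\tau(\chi_2)$, we have
\[ \E\big(W(\pi\otimes\chi)\chi(r)\overline\chi(k)\mid q\big)=\frac{W_q}{\sqrt q}\,C_{q_1,q_2}(k), \]
where
\[ C_{q_1,q_2}(k)=K_{q_1}\Big(\frac k{q_\pi rq_2^3}\Big)K_{q_2}\Big(\frac k{q_\pi rq_1^3}\Big). \]
Fix $q_2$ and apply the Cauchy--Schwarz inequality in $k$, keeping the average over $q_1$ inside. As $\sum|\lambda_\pi(k)|^2k^{-1-2\eps}\ll1$, this gives
\[ |\E(B(s,\chi)\chi(r))|^2\ll Q^{-1+6\eps}\max_{q_2}\ \E_{q_1,q_1'}\Big|\sum_{k\le Y}C_{q_1,q_2}(k)\overline{C_{q_1',q_2}(k)}\Big|, \]
where $q_1'$ is an independent copy of $q_1$.

Because $q_1'<q_2$, for given $q_1$ at most six values of $q_1'$ satisfy $(q_1')^3\equiv\pm q_1^3\pmod{q_2}$. These pairs contribute $O(YQ^{-1/2}\log Q)$ to the last average. For the other pairs, the summand is a product of three functions with the distinct prime periods $q_1,q_1',q_2$, and \eqref{corr} applies to each of them. Since $Y<q_1q_1'q_2$, completing the sum bounds it by $O(\sqrt{q_1q_1'q_2}\log Q)$. The average is therefore $O(Q^{3/4+2\eps})$, which proves \eqref{dualthree}.

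Proposition~\ref{moment} now yields a primitive $\chi$ of conductor in $(2Q,8Q]$ with $|F|\ge\frac12|G|-O(1)$. We conclude by \eqref{gainq}, since $c_0\sqrt\theta$ can be taken arbitrarily close to $\frac12$.
\end{proof}

\subsection{Arbitrary degree}

As in \cite{BS2}, we convolve the $L$-function along a vertical line. The kernel is chosen so that the result is a very short Dirichlet polynomial.

\begin{proof}[Proof of Theorem~\ref{gld}]
Fix $0<\alpha<\frac14$ and put
\[ U=\alpha\log Q,\qquad T=2\sqrt d/\alpha,\qquad \phi(t)=\frac{\sin Ut}{\pi t}\,e^{-\alpha Ut^2/2}. \]
If $Z$ is a centered Gaussian variable of variance $\alpha U$, then
\[ V(k):=\int_{\mathbb R}\phi(t)k^{-it}\,dt=\mathbb P(|\log k-Z|<U). \]
For $1\le k\le Q^{\alpha/2}$ we have $1-V(k)\le2Q^{-1/8}$. For $k>Q^{8\alpha}$ we have $\log k-U\ge\frac78\log k$, so that $V(k)\le k^{-3/\alpha}$.

The function $\phi$ is entire and decays rapidly in horizontal strips. We may therefore shift the contour into the region of absolute convergence and integrate term by term, to find
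\[ \int_{\mathbb R}L(\sigma+it,\pi\otimes\chi)\phi(t)\,dt=D+O(1),\qquad D=\sum_{k\le Q^{8\alpha}}\frac{\lambda_\pi(k)\chi(k)}{k^\sigma}V(k). \]
For $|t|\ge T$ we have $e^{-\alpha Ut^2/4}\le Q^{-d}$. By \eqref{convex}, this range contributes $O(1)$ when $q\le2Q$. Hence
\[ |D|\ll1+\log Q\cdot\max_{|t|\le T}|L(\sigma+it,\pi\otimes\chi)|. \]

The weight in $D$, viewed as a function of $h(r)$, is a cutoff. Apply Proposition~\ref{moment} to the family (F1) with $F=D$. Condition \eqref{range} holds if $|\mathcal B|\ge Q^\beta$ with $\beta>\theta+4\alpha$. By \eqref{gainq}, every such $\mathcal B$ contains a prime satisfying \eqref{gldbound}, provided that $c<c_0\theta^{1-\sigma}$. For $\sigma=\frac12$, take $\theta<1$ slightly larger than $c^2/2$ and $\alpha$ small. Letting $\mathcal B$ consist of all primes in $(Q,2Q]$ gives the first statement, and letting it consist of the exceptional ones gives the second. For $\sigma>\frac12$, take both $\theta$ and $\alpha$ small.
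\end{proof}

\section{Construction of resonators}\label{construction}

It remains to prove Proposition~\ref{resonator}. We start from an Euler product and keep only its large coefficients.

\subsection{Preliminary computations}

We use Chernoff's inequality in the following form. Let $S$ be a sum of independent random variables with values in $[0,b]$, and suppose that $\E S\le(1-\eps)t$ with $0<\eps<1$. Then
\begin{equation}\label{chernoff}
\mathbb P(S>t)\le\exp(-\eps^2t/(4b)).
\end{equation}
This is Markov's inequality applied to $\exp(\eps S/(2b))$.

Let $P$ be a set of primes $p\le(\log N)^{1/\delta}$ with $w(p)\ne0$, and let $0<b_p\le1$ for $p\in P$. These data depend on $N$. Put
\[ Z_p=1+2b_p^2,\qquad x_p=\frac{2b_pw(p)}{Z_p\,p^\sigma},\qquad y_p=\frac{b_p^2v(p)}{Z_p\,p^{2\sigma}}. \]

\begin{lemma}\label{product}
Suppose that, as $N\to\infty$ through some set,
\begin{equation}\label{small}
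\max_{p\in P}(x_p+y_p)=o(1),\qquad\sum_{p\in P}y_p=o\Big(\sum_{p\in P}x_p\Big),\qquad\sum_{p\in P}x_p\le\sqrt{\log N}.
\end{equation}
Suppose also that one of the following holds.
\begin{enumerate}
\item[(i)] All $b_p$ equal $1$, and $3^{|P|}\le N$.
\item[(ii)] We have $\log(1/b_p)\ll\log_2N$ and, for some fixed $\eps>0$,
\[ \sum_{p\in P}(2b_p^2+x_p+y_p)(1+\log b_p^{-2})\le(1-\eps)\log N. \]
\end{enumerate}
Then for large $N$ in this set there is a resonator of size $N$ with $\log|G|\sim\sum_{p\in P}x_p$.
\end{lemma}

\begin{proof}
Since $\lambda(p)\lambda(p^{-1})\ge0$, there is $z_p$ of modulus $1$ with $\lambda(p)=|\lambda(p)|z_p$ and $\lambda(p^{-1})=|\lambda(p^{-1})|\overline{z_p}$. Let $M_0$ be the set of $m=\prod_{p\in P}p^{e_p}$ with $e_p\in\{-1,0,1\}$, and define
\[ \rho(m)=\prod_{p\in P}Z_p^{-1/2}b_p^{|e_p|}z_p^{e_p},\qquad M=\{m\in M_0:|\rho(m)|^2\ge1/N\}. \]
As $\sum_{m\in M_0}|\rho(m)|^2=1$, properties (R1) and (R2) hold.

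For $m,n\in M_0$ put $A(m,n)=\rho(m)\overline{\rho(n)}\lambda(n/m)h(n/m)^{-\sigma}$, and let
\[ G=\sum_{m,n\in M_0}A(m,n),\qquad G^+=\sum_{m,n\in M_0}|A(m,n)|. \]
Both sums are Euler products. At $p$, the pairs of equal exponents contribute $1$. The four pairs of exponents differing by $1$ give nonnegative terms with sum $x_p$, by the choice of $z_p$. The remaining two pairs give terms whose absolute values sum to $y_p$. By \eqref{small},
\[ \log|G|\sim\sum x_p,\qquad G^+=\prod(1+x_p+y_p)\le\exp(2\sqrt{\log N}). \]

Give the pair $(m,n)$ the probability $|A(m,n)|/G^+$. The pairs of exponents at different primes are then independent. Call $(m,n)$ \emph{bad} if $m\notin M$, or $n\notin M$, or $h(n/m)>H$. For any cutoff $V$, the left-hand side of (R3) is at most
\[ G^+\big(H^{-1}+4\,\mathbb P(\text{bad})\big). \]
It is therefore enough to show that $\mathbb P(\text{bad})\ll\exp(-(\log N)^{3/5})$.

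The exponents of $m$ and $n$ at $p$ differ with probability at most $x_p+y_p$. So $\log h(n/m)$ is a sum of independent variables of size $O(\log_2N)$, and its mean is $O(\sqrt{\log N}\log_2N)$. Now \eqref{chernoff} with $t=(\log N)^{2/3}$ bounds $\mathbb P(h(n/m)>H)$ as required.

In case (i) we have $M=M_0$ and we are done. In case (ii), note that $m\notin M$ exactly when
\[ \sum_{p\in P}\big(\log Z_p+|e_p|\log b_p^{-2}\big)>\log N. \]
The summands are independent, nonnegative and $O(\log_2N)$. Since $\log Z_p\le2b_p^2$ and $\mathbb P(e_p\ne0)\le2b_p^2+x_p+y_p$, the sum has mean at most $(1-\eps)\log N$. By \eqref{chernoff}, $\mathbb P(m\notin M)\le\exp(-c\log N/\log_2N)$ for some $c>0$. The same argument applies to $n$.
\end{proof}

\subsection{Choice of scale}

In the absence of the Ramanujan bound, we sort the primes by the size of $w(p)^2/p$ rather than by the size of $p$. For $w(p)\ne0$ put $u_p=\log(p/w(p)^2)$. By \eqref{A2},
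\begin{equation}\label{up}
u_p\ge2\delta\log p-O(1).
\end{equation}
For large real $a$ define
\[ P(a)=\Big\{p:(\log a)^2<u_p-a\le\frac a{\log a}\Big\},\qquad S(a)=\sum_{p\in P(a)}\frac{w(p)^2}{p\,(u_p-a)}. \]

\begin{lemma}\label{scale}
We have $\limsup_{a\to\infty}aS(a)/\log a\ge\kappa$. If $\lambda$ is moderate, the same holds for the limit inferior.
\end{lemma}

\begin{proof}
If $u=u_p$ is large, then $p\in P(a)$ whenever $2(\log u)^2\le u-a\le u/(2\log u)$. The integral of $1/((u-a)\log a)$ over these $a$ is $1+o(1)$. Hence, for fixed large $a_0$ and $U\to\infty$,
\[ \int_{a_0}^U\frac{S(a)}{\log a}\,da\ge(1+o(1))\sum_{u_p\le U}\frac{w(p)^2}p-O(1). \]
The primes with $w(p)<1/\log p$ contribute $O(1)$ to $\sum w(p)^2/p$. All other primes up to $e^{U/2}$ satisfy $u_p\le U$. By \eqref{A3} the right-hand side is thus at least $(\kappa+o(1))\log U$, and the first claim follows.

Let $\lambda$ be moderate. By \eqref{A3} and partial summation, $\sum_{x<p\le ex}w(p)^2/p\sim\kappa/\log x$. The primes with $w(p)<1/\log a$ or $w(p)>\log a$ contribute $O((\log a)^{-2}/\log x)$ to this sum, by Chebyshev's estimate and the fourth moment bound respectively. Take $x=e^{a+j}$ for the integers $j$ with $2(\log a)^2\le j\le a/(2\log a)$. The remaining primes in $(x,ex]$ satisfy $u_p-a=j+O(\log_2a)$ and lie in $P(a)$. Therefore
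\[ S(a)\ge(\kappa+o(1))\sum_j\frac1{aj}=(\kappa+o(1))\frac{\log a}a.\qedhere \]
\end{proof}

\subsection{Lower bounds}

\begin{proof}[Proof of Proposition~\ref{resonator} for $\sigma=\frac12$]
Fix a small $\eps>0$ and define $a$ by
\[ e^a=(1-\eps)\frac{\log N\log_2N}{2\kappa\log_3N}. \]
Then $a\sim\log_2N$, and every large $a$ arises from some large $N$. By Lemma~\ref{scale}, $S(a)\ge(1-\eps)\kappa(\log a)/a$ for an unbounded set of $N$, and for all large $N$ if $\lambda$ is moderate. Take such an $N$. Each term of $S(a)$ is at most $e^{-a}$, so there is a subset $P\subset P(a)$ whose contribution $S$ to $S(a)$ satisfies
\[ (1-\eps)\kappa\frac{\log a}a\le S\le\kappa\frac{\log a}a. \]
By \eqref{up}, the primes in $P$ are at most $(\log N)^{1/\delta}$. Put
\[ \ell_p=u_p-a,\qquad b_p=\frac{e^{-\ell_p/2}}{\ell_p}=\frac{e^{a/2}w(p)}{\ell_p\sqrt p}. \]
Then $b_p\le e^{-(\log a)^2/2}$ and $1+\log b_p^{-2}\sim\ell_p\le a$, uniformly in $p$. Moreover
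\begin{equation}\label{sums}
\sum_{p\in P}x_p\sim2e^{a/2}S\asymp\LL(N),\qquad\sum_{p\in P}2b_p^2\ell_p=2e^aS\le(1-\eps+o(1))\log N.
\end{equation}

From \eqref{A1} we get $v(p)\ll p$ and $\sum_{p\le x}v(p)^2/p^2\ll\log x$. The first bound shows that $y_p\ll b_p^2$, and clearly $x_p\le2e^{-a/2}$. By the second bound and the Cauchy--Schwarz inequality,
\[ \sum_{p\in P}y_p\ll\Big(\sum_{p\in P}b_p^4\Big)^{1/2}\sqrt{\log_2N}\ll e^{-(\log a)^2/2}\sqrt{\log N\log_2N}=o(\LL(N)). \]
So \eqref{small} holds. By \eqref{sums}, the sum in condition (ii) of Lemma~\ref{product} is at most
\[ (1-\eps+o(1))\log N+O(a\LL(N))\le(1-\eps/2)\log N. \]
The lemma gives a resonator with
\[ \log|G|\sim2e^{a/2}S\ge\big((1-\eps)^{3/2}\sqrt{2\kappa}+o(1)\big)\LL(N), \]
which proves \eqref{gain} when $\eps$ is small enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{resonator} for $\frac12<\sigma<1$]
Let $y=\frac12\log N\log_2N$, let $P$ consist of the primes in $(y,ey]$ with $w(p)\ne0$, and take $b_p=1$. Since $\frac12(e-1)\log3<1$, the prime number theorem gives condition (i) of Lemma~\ref{product}. By \eqref{A3}, the fourth moment bound and H\"older's inequality, $\sum_{p\in P}w(p)\asymp y/\log y$. Hence
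\[ \sum_{p\in P}x_p\asymp\frac{y^{1-\sigma}}{\log y}\asymp\LL_\sigma(N). \]
By \eqref{A1} we have $\sum_{p\in P}v(p)\ll y^{3/2}$, so that $\sum y_p\ll y^{3/2-2\sigma}=o(y^{1-\sigma}/\log y)$. Finally $x_p\ll y^{1/2-\sigma}$ and $y_p\ll y^{1-2\sigma}$. Thus \eqref{small} holds, and Lemma~\ref{product} completes the proof.
\end{proof}

\end{document}
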